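\documentclass[a4paper,10pt]{article}

\usepackage{amssymb, amsmath, amsthm}

\newcommand \R{\mathbb{R}}
\newcommand \la{\lambda}
\newcommand \id{\mathrm{id}}
\newcommand \<{\langle}
\renewcommand \>{\rangle}
\newcommand \g{\mathfrak{g}}
\newcommand \n{\mathfrak{n}}
\newcommand \s{\mathfrak{s}}
\newcommand \ag{\mathfrak{a}}
\newcommand \cg{\mathfrak{c}}
\newcommand \kg{\mathfrak{k}}
\newcommand \rg{\mathfrak{r}}
\newcommand \tg{\mathfrak{t}}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\ric}{ric}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\Hess}{Hess}
\DeclareMathOperator{\Div}{div}
\DeclareMathOperator{\Der}{Der}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Isom}{Isom}
\DeclareMathOperator{\Span}{Span}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
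\newtheorem{proposition}{Proposition}

\theoremstyle{definition}
\newtheorem{definition}{Definition}

\theoremstyle{remark}
\newtheorem{remark}{Remark}
\newtheorem{example}{Example}

\begin{document}

\title{Nilradicals of isometry groups of Einstein manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Einstein solvmanifolds are standard, and an Einstein manifold of negative scalar curvature with a cocompact connected
group of isometries is the product of a solvmanifold and a compact manifold. We study what happens without
connectedness and compactness. A nilpotent algebra of Killing fields on an arbitrary complete Einstein manifold of
negative scalar curvature is shown to give a sharp lower bound for the spectrum of the Laplacian. From the case of
equality we obtain the standardness of every isometry group of finite covolume, connected or not, and the structure of
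the manifold. In particular, a complete Einstein manifold of negative scalar curvature and finite volume is finitely
covered by the product of a locally symmetric space and a manifold with no local Killing fields.
\end{abstract}

\section{Introduction}
\label{s:intro}

By Bochner's theorem, a compact Einstein manifold of negative scalar curvature has no Killing fields. A noncompact one
may have many, the basic examples being the Einstein \emph{solvmanifolds}, simply connected solvable Lie groups with a
left-invariant Einstein metric. Heber \cite{H} developed their structure theory assuming that they are
\emph{standard}, that is, that the derived algebra has an abelian orthogonal complement. Nikolayevsky \cite{Ni}
found that this property can be forced by the nilradical $\n$ alone. He introduced the \emph{pre-Einstein derivation}
$\phi_\n$, a real semisimple derivation, unique up to conjugation, such that $\Tr (\phi_\n A) = \Tr A$ for all
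$A \in \Der(\n)$, and proved the standardness when $\phi_\n > 0$ and $\ad_{\phi_\n} \ge 0$ \cite[Theorem~1]{Ni}.
Soon afterwards Lauret \cite{L1} removed both conditions.

Geometrically, the standardness means that the distribution orthogonal to the orbits of the nilradical is integrable
(see \cite[Lemma~1]{Ni}). In this form it makes sense for any group of isometries. B\"ohm and Lafuente \cite{BL1}
established it for connected groups acting cocompactly with a single orbit type, and deduced the Alekseevskii
Conjecture. They then conjectured that an Einstein manifold of negative scalar curvature with a cocompact connected
group of isometries is the product of a homogeneous space and a compact manifold, and proved this for unimodular groups
\cite{BL2}. The conjecture has just been confirmed by Martinez Wagner \cite{MW}. To our knowledge, this is the
strongest result in this direction.

All these theorems need a \emph{connected} group with a \emph{compact} orbit space. For instance, they do not apply to
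the universal cover of a compact Einstein manifold unless the identity component of its isometry group is already
cocompact. We therefore ask: \emph{what does the Einstein equation impose on a group of isometries when these two
assumptions are dropped?}

\bigskip

Throughout the paper, $(M,g)$ is a connected complete Riemannian manifold and $G$ is a closed subgroup of $\Isom(M)$,
with the identity component $G_0$ and the Lie algebra $\g$. The group may have infinitely many components and the
action may have singular orbits. No bound on the sectional curvature or on the injectivity radius is assumed.

We call a function $w$ on $M$ a \emph{density}, if $w \circ \gamma = |\det \Ad_\gamma| \, w$ for all $\gamma \in G$.
\emph{Half-densities} are defined in the same way, with the factor $|\det \Ad_\gamma|^{1/2}$. Densities can be
integrated over $M/G$ (Section~\ref{ss:int}). Put
\[
\la(M,G) = \inf \Bigl\{ \int_{M/G} \|\nabla \psi\|^2 \; \Big| \;
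\psi \in W^{1,2}_{\mathrm{loc}}(M) \text{ is a half-density}, \ \int_{M/G} \psi^2 = 1 \Bigr\}.
\]
For a discrete group $\Gamma$ acting freely, this is the bottom $\la_0(M/\Gamma)$ of the spectrum of the Laplacian.

\begin{definition}
The group $G$ is \emph{cofinite}, if there is a positive harmonic density $w$ with $\int_{M/G} w < \infty$.
\end{definition}

Every cocompact group is cofinite, and a unimodular group is cofinite if and only if $M/G$ has finite volume
(Lemma~\ref{l:cofinite}). In general, the condition says that the Brownian motion of $M$, projected to $M/G$, has a
stationary probability measure.

Lauret's stratification attaches to every nilpotent Lie algebra $\n \ne 0$ a number
$b(\n) \ge \max(1, \Tr \phi_\n)$, which equals $\dim \n$ when $\n$ is abelian (Section~\ref{ss:filt}). Our first
theorem makes no assumption on the orbit space.

\begin{theorem}\label{th:spec}
1. Suppose that $-\kappa g \le \Ric \le -g$. Then for any nilpotent $\Ad G$-invariant subalgebra $\n \subset \g$,
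\[
\la(M,G) \ge \frac{b(\n)}{4\kappa}.
\]
Consequently, $\la_0(M/\Gamma) \ge b(\n)/(4\kappa)$ for any nilpotent Lie algebra $\n$ of Killing fields on $M$ and
any discrete group of isometries $\Gamma$, possibly trivial, which acts freely and normalizes $\n$.

2. Let $\Ric = -g$ and let $\n$ be the nilradical of $\g$. The infimum $\la(M,G)$ is attained and equals $b(\n)/4$
if and only if $G$ is cofinite.
\end{theorem}

Thus a complete manifold with $\Ric = -g$ and $\la_0 < \frac14$ has a discrete isometry group. The hyperbolic plane
shows that $\frac14$ is optimal. The case of equality gives the standardness.

\begin{theorem}\label{th:standard}
Let $\Ric = -g$ and let $G$ be cofinite. Then the nilradical $N$ of $G_0$ is simply connected and acts freely, and
there is a complete totally geodesic submanifold which meets every $N$-orbit orthogonally and exactly once. Every
$N$-orbit is a nilsoliton: its Ricci operator is $-\id + \phi$, where $\phi$ is a positive pre-Einstein derivation of
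the Lie algebra of $N$.
\end{theorem}

For a solvable group acting on itself, this is Lauret's theorem. Some assumption on $M/G$ is necessary, as the
distribution orthogonal to the orbits of a screw motion of the hyperbolic $3$-space is not integrable.

Our main result describes the whole manifold. In the next three theorems either factor may be a point.

\begin{theorem}\label{th:structure}
Let $\Ric = -g$ and suppose that some closed subgroup of $\Isom(M)$ is cofinite. Then there are a simply connected
solvable Lie group $S$ and a complete Riemannian manifold $(B, g_B)$ such that $M = S \times B$ and
$g = g_z + g_B$ along $S \times \{z\}$, $z \in B$, with the following properties.

1. The metrics $g_z$ are pairwise isometric standard left-invariant Einstein metrics on $S$, with the Einstein
constant $-1$.

2. The submanifolds $S \times \{z\}$ are minimal and are precisely the orbits of $\Isom(M)_0$.

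3. The restrictions $h_z$ of the $g_z$'s to the nilradical $\n$ of the Lie algebra of $S$ define a harmonic map $h$
from $B$ to the symmetric space of inner products on $\n$, and
\[
\Ric_B = -g_B + \tfrac14 \Tr \bigl( (h^{-1} dh)^2 \bigr) \le 0.
\]
\end{theorem}

The map $h$ can be nonconstant, even for a simply connected $M$ with a cocompact isometry group
(Example~\ref{ex:higgs}, which comes from a construction of Lafuente and Thompson \cite{LT}). In two cases, however,
it must be constant.

\begin{theorem}\label{th:split}
Let $\Ric = -g$ and let $G$ be cofinite. The decomposition in Theorem~\ref{th:structure} is a Riemannian product of
Einstein manifolds in each of the following cases:

(a) $G$ has finitely many components; then $B$ has finite volume;

(b) $G$ is unimodular; then $S$ is a symmetric space of noncompact type and $\Isom(B)$ is discrete.
\end{theorem}

For a connected cocompact $G$, assertion (a) is \cite[Theorem~A]{MW} and assertion (b) is the splitting of
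\cite[Theorem~A]{BL2}. Our proofs use neither these theorems nor the Alekseevskii Conjecture, which is the
homogeneous case of Theorem~\ref{th:structure}. Applying (b) to a group of deck transformations we obtain the
following extension of Bochner's theorem to local Killing fields.

\begin{theorem}\label{th:volume}
Any complete Einstein manifold of negative scalar curvature and finite volume has a finite cover which is the
Riemannian product of a locally symmetric space of noncompact type and an Einstein manifold with no nonzero local
Killing fields.
\end{theorem}

So if the universal cover is irreducible, a single nonzero local Killing field makes the manifold locally symmetric.
This appears to be new already for compact manifolds. It is the Einstein counterpart of the theorem of Nadel \cite{Na}
and Frankel \cite{F} on compact complex manifolds with an ample canonical bundle. Related results for nonpositively
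curved and for aspherical manifolds are due to Eberlein \cite{E} and to Farb and Weinberger \cite{FW}. We do not know
whether the finiteness of the volume can be relaxed to its subexponential growth.

Several ingredients of the proofs are borrowed. The weighted volume of the orbits, the estimate of its Laplacian, the
use of an invariant measure on the orbit space and the maximum principle for the scalar curvature of the orbits come
from \cite{BL1, BL2}. The idea to prove that $M/N$ has nonpositive Ricci curvature and to combine this with the
Bochner formula for Killing fields comes from \cite{MW}. Integrating the Bochner formula for the logarithm of a
positive harmonic function is a known device in entropy estimates, see \cite{Wa}. What we add is the spectral form of
the argument, an integration by parts which is insensitive to singular orbits and to the geometry at infinity
(Lemma~\ref{l:parts}), and a direct passage from a solvable subgroup to the full isometry group.

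Section~\ref{s:facts} collects the algebraic and the analytic tools. The first assertion of Theorem~\ref{th:spec} is
proved in Section~\ref{s:spec}, and the second one, together with Theorem~\ref{th:standard}, in
Section~\ref{s:standard}. Section~\ref{s:structure} contains the proof of Theorem~\ref{th:structure}.
Theorems~\ref{th:split} and \ref{th:volume} are deduced in Section~\ref{s:appl}, which ends with the example.

\section{Preliminaries}
\label{s:facts}

We identify $\g$ with an algebra of Killing fields, so that $\Ad_\gamma X = \gamma_* X$, and use the bracket of
vector fields. Symmetric forms are identified with symmetric operators, and $\Delta = \Div \nabla$. Being closed in
$\Isom(M)$, the group $G$ acts properly. The letter $C$ denotes various constants.

\subsection{Nilpotent Lie algebras}
\label{ss:filt}

Let $\n$ be a nilpotent Lie algebra of dimension $n$, with the bracket $\mu$. For $A \in \End(\n)$, put
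$A.\mu = A\mu(\cdot,\cdot) - \mu(A\cdot,\cdot) - \mu(\cdot,A\cdot)$. The Ricci operator of an inner product on $\n$
is determined by
\begin{equation}\label{eq:ricnil}
\Tr (\ric \circ A) = \tfrac14 \<A.\mu, \mu\>,
\end{equation}
where $\|\mu\|^2 = \sum_{i,j} \|\mu(X_i,X_j)\|^2$ for an orthonormal basis $\{X_i\}$ (see \cite[Section~2]{Ni}). In
particular, $\Tr \ric = -\frac14\|\mu\|^2$, and $\Tr(\ric \circ A) = 0$ for $A \in \Der(\n)$.

\begin{lemma}[{\cite[Section~2]{L1}}]\label{l:filt}
There exist a basis $e_1, \dots, e_n$ for $\n$ and numbers $0 < \alpha_1 \le \dots \le \alpha_n$ with
$\sum \alpha_i^2 = \sum \alpha_i$ such that the subspaces $\n_t = \Span(e_i \,|\, \alpha_i \ge t)$ are
$\Aut(\n)$-invariant, $[\n_s, \n_t] \subset \n_{s+t}$, and
\begin{equation}\label{eq:trace}
\int_0^\infty \Tr A_{|\n_t} \, dt = \Tr A \quad \text{for all } A \in \Der(\n).
\end{equation}
\end{lemma}

For an abelian $\n$ one takes $\alpha_i = 1$. Otherwise, in the notation of \cite{L1}, one chooses the basis so that
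$\mu \in \mathcal{S}_\beta \cap W_\beta$, and the $\alpha_i$'s are the entries of the positive diagonal matrix
$\id + \beta/\|\beta\|^2$. The listed properties then read $\Tr \beta = -1$, $\Aut(\mu) \subset P_\beta$,
$\mu \in W_\beta$, and $\Tr (\beta A) = 0$, respectively.

We set $b(\n) = \sum \alpha_i$ and $b(0) = 0$. If $\n \ne 0$, then $\alpha_n \ge 1$, so $b(\n) \ge 1$. The $e_i$'s can
be chosen to be eigenvectors of $\phi_\n$, with eigenvalues $\phi_i$. Then
$\sum \alpha_i \phi_i = \sum \phi_i = \sum \phi_i^2$, and so $b(\n) - \Tr \phi_\n = \sum (\alpha_i - \phi_i)^2 \ge 0$.
As the algebraic group $\Aut(\n)$ has finitely many components, \eqref{eq:trace} integrates to
\begin{equation}\label{eq:det}
\int_0^\infty \log |\det A_{|\n_t}| \, dt = \log |\det A| \quad \text{for all } A \in \Aut(\n).
\end{equation}

\subsection{Manifolds with the Ricci curvature bounded below}

In the rest of this section $\Ric \ge -\kappa g$, $\kappa > 0$. We use the following well-known facts.

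\smallskip
(A) The heat semigroup satisfies $e^{t\Delta} 1 = 1$ \cite{Y}. For a positive harmonic function $w$, the gradient of
$\log w$ is bounded \cite{CY}.

(B) If a smooth function $u \ge 0$ satisfies $\Delta u \ge c \, u \, ((u/a)^{\varepsilon} - 1)$ with some constants
$a, c, \varepsilon > 0$, then $u \le a$. This is the Omori--Yau principle applied to $(1+u)^{-\varepsilon/2}$, see
\cite{CY}.

(C) For $u \in C_c^\infty(M)$ and $m = \dim M$, the Bakry--Ledoux inequality
\[
\|\nabla e^{t\Delta} u\|^2 + \tfrac{2t}{m} (\Delta e^{t\Delta} u)^2 \le e^{2\kappa t} \sup \|\nabla u\|^2
\]
holds \cite{BaL, W}. By approximation, it holds for all bounded Lipschitz functions.
\smallskip

Let $d$ be the distance to a fixed $G$-orbit and let $u_R = \min(1, \max(0, 2 - d/R))$. Integrating the bound (C) for
$\Delta e^{t\Delta} u_R$ over $t \in (0,1]$ we get $|e^{\Delta} u_R - u_R| \le C/R$. Compose $e^{\Delta} u_R$ with a
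fixed nondecreasing smooth function equal to $0$ on $(-\infty, \frac14]$ and to $1$ on $[\frac34, \infty)$. For large
$R$ this gives smooth $G$-invariant functions $\zeta_R : M \to [0,1]$ such that
\begin{equation}\label{eq:zeta}
\zeta_R = 1 \text{ for } d \le R, \qquad \zeta_R = 0 \text{ for } d \ge 2R, \qquad
\|\nabla \zeta_R\| + |\Delta \zeta_R| \le C/R.
\end{equation}

\subsection{Integration over the orbit space}
\label{ss:int}

Let $d\gamma$ be a left Haar measure on $G$ and let $\delta(\gamma) = |\det \Ad_\gamma|$, so that the inversion takes
$d\gamma$ to $\delta(\gamma) d\gamma$. By properness, there is a smooth function $\chi \ge 0$ whose support meets
every set $\{d \le R\}$ in a compact set and which satisfies
\[
\int_G \chi(\gamma^{-1} x) \, d\gamma = \int_G \chi(\gamma x) \, \delta(\gamma) \, d\gamma = 1, \qquad x \in M.
\]
It can be chosen positive on any given compact set. For a density $w$, define $\int_{M/G} w = \int_M \chi w$.
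Inserting the factor $\int_G \chi'(\gamma^{-1}x) d\gamma = 1$ for another such function $\chi'$ and substituting
$x = \gamma y$, we see that this does not depend on $\chi$. The same substitution shows that for a locally integrable
vector field $Z$ supported in some $\{d \le R\}$ and satisfying $Z(\gamma x) = \delta(\gamma) \gamma_* (Z(x))$,
\begin{equation}\label{eq:chi}
\int_M \<Z, \nabla \chi\> = \int_M \chi \, \Bigl\< Z, \nabla \int_G (\chi \circ \gamma) \, \delta(\gamma) \, d\gamma
\Bigr\> = 0.
\end{equation}

With a smooth positive density $w$ such that $\int_{M/G} w = 1$ we always associate
\[
\rho = -\log w, \qquad \xi = \nabla \rho, \qquad q = \|\xi\|^2,
\]
and the probability measure $\nu$ on $M/G$ given by $\int u \, d\nu = \int_{M/G} u w$. The field $\xi$ is
$G$-invariant, and $w$ is harmonic if and only if $\Delta \rho = q$. By \eqref{eq:chi}, any smooth $G$-invariant field
$Z$ supported in some $\{d \le R\}$ satisfies
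\begin{equation}\label{eq:div}
\int (\Div Z - \<Z, \xi\>) \, d\nu = 0.
\end{equation}

Suppose that a continuous function $F : M \to [-\infty, \infty)$, $F \not\equiv -\infty$, is smooth and satisfies
$\Delta F \ge 0$ where it is finite. Then $F$ is subharmonic, as the decreasing limit of the functions $\max(F, -k)$.
Hence $F$ is finite almost everywhere, belongs to $W^{1,1}_{\mathrm{loc}}$, and its distributional Laplacian is a
nonnegative measure. Below, $\Delta F$ always means the pointwise Laplacian, which is dominated by that measure.

\begin{lemma}\label{l:parts}
Assume that $\int q \, d\nu < \infty$. Let $F : M \to [-\infty, \infty)$ be continuous, finite almost everywhere and
smooth where finite. Suppose that every $\gamma \in G$ changes $F$ by an additive constant and that
$\xi F \in L^1(\nu)$.

1. If $\Delta F \ge 0$ and $|\<\nabla F, \nabla u\>| \le C \|\Hess u\|$ for all smooth $G$-invariant functions $u$,
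then $\int \Delta F \, d\nu \le \int \xi F \, d\nu$.

2. If $w$ is harmonic and $F$ is $G$-invariant, then $\int \xi F \, d\nu = 0$.
\end{lemma}

\begin{proof}
1. Write $\zeta = \zeta_R$. By the Bochner formula and \eqref{eq:div},
\[
\int \|\Hess \zeta\|^2 d\nu = \int \bigl( \Hess \zeta (\nabla \zeta, \xi) + (\Delta \zeta)^2
- (\xi \zeta) \Delta \zeta - \Ric(\nabla \zeta, \nabla \zeta) \bigr) d\nu.
\]
So \eqref{eq:zeta} implies that the $L^2(\nu)$-norm of $\Hess \zeta$ is at most $C/R$. Testing the distributional
Laplacian of $F$ against $\chi \zeta w$ and using \eqref{eq:chi} for $Z = \zeta w \nabla F$ we get
\[
\int \zeta \Delta F \, d\nu \le \int \zeta \, \xi F \, d\nu - \int \<\nabla F, \nabla \zeta\> \, d\nu.
\]
The last integral tends to zero as $R \to \infty$.

2. Take smooth functions $\theta_k$ on $\R$ such that $\theta_k'$ has compact support, $0 \le \theta_k' \le 1$, and
$\theta_k' = 1$ on $[-k,k]$. Then $\theta_k(F)$ is smooth and bounded on $M$. As $\Div \xi = q$, equation
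\eqref{eq:div} for $Z = \zeta \theta_k(F) \xi$ gives
$\int \zeta \, \theta_k'(F) \, \xi F \, d\nu = - \int \theta_k(F) \, \xi \zeta \, d\nu$. Let $R \to \infty$, and then
$k \to \infty$.
\end{proof}

\begin{lemma}\label{l:cofinite}
1. If $M/G$ is compact, then $G$ is cofinite.

2. Let $H \subset G$ be a closed subgroup. If $H$ is cofinite, then so is $G$. The converse is true if $G/H$ is
compact.

3. A unimodular group $G$ is cofinite if and only if $\int_{M/G} 1 < \infty$.
\end{lemma}

\begin{proof}
The heat semigroup commutes with $G$, so it acts on the bounded continuous functions on $M/G$ and, by (A), on the
probability measures. We claim that $G$ is cofinite if and only if some probability measure is stationary.

For $u \in C_c^\infty(M)$, put $\bar u(x) = \int_G u(\gamma^{-1} x) d\gamma$. Then
$\int_{M/G} \bar u w = \int_M u w$ for any density $w$. If $w$ is positive and harmonic, then $e^{t\Delta} w \le w$.
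So the image of the corresponding measure $\nu$ under $e^{t\Delta}$ is at most $\nu$. Having the same mass, it equals
$\nu$. Conversely, if $\nu$ is stationary, then $\int \Delta \bar u \, d\nu = 0$ for all $u$. Hence the measure
$u \mapsto \int \bar u \, d\nu$ on $M$ is given by a positive harmonic function, which by construction is a density
of integral $1$. This proves the claim.

If the time averages over $[0,t]$ of the evolution of a probability measure form a tight family, then any of their
limit points as $t \to \infty$ is stationary. This proves assertion 1. The projection $M/H \to M/G$ takes stationary
measures to stationary ones. If $G/H$ is compact, the projection is proper. Lift a stationary measure $\nu$ from $M/G$
to a probability measure on $M/H$. All its time averages project to $\nu$, so they form a tight family. This proves
assertion 2.

For a unimodular $G$, densities are $G$-invariant functions. A positive harmonic density of integral $1$ is then
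constant, by (A) and assertion 2 of Lemma~\ref{l:parts} with $F = \rho$. Assertion 3 follows.
\end{proof}

\section{Weighted volume. Proof of the inequality in Theorem~\ref{th:spec}}
\label{s:spec}

Let $\n \ne 0$ be a nilpotent Lie algebra of Killing fields, with the filtration of Lemma~\ref{l:filt}, and let
$b = b(\n)$. Denote by $v_t(x)$ the norm at $x \in M$ of the exterior product of those $e_i$'s which lie in $\n_t$
(with $v_t = 1$, if $\n_t = 0$). Following \cite{BL1, BL2}, consider the volume and the logarithmic weighted volume of
the orbits:
\[
v = v_0, \qquad f = \int_0^\infty \log v_t \, dt.
\]
The integral is a finite linear combination with positive coefficients, in which $\log v$ occurs since $\alpha_1 > 0$.
So $f : M \to [-\infty, \infty)$ is continuous, is smooth on $M' = \{v > 0\}$, and equals $-\infty$ elsewhere.

At $x \in M'$ we identify $\n$ with its image in $T_xM$, the \emph{vertical} space, and call the orthogonal
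complement \emph{horizontal}. Choose a basis $\{X_i\}$ for $\n$, orthonormal at $x$, such that
$\n_t = \Span(X_i \,|\, \alpha_i \ge t)$. Its structure constants $c_{ij}^k$ vanish unless
$\alpha_k \ge \alpha_i + \alpha_j$. Let $\Lambda$ be the symmetric operator on $T_xM$ which is zero on the horizontal
space and satisfies $\Lambda X_i = \alpha_i X_i$. Then $\Tr \Lambda = \|\Lambda\|^2 = b$. Let $\Omega_k$ be the
restriction of the two-form $\<\nabla_{\cdot} X_k, \cdot\>$ to the horizontal space, and $\Pi_{ik}$ the horizontal
part of $\nabla_{X_i} X_k$.

\begin{lemma}\label{l:f}
1. If $u$ is annihilated by $\n$, then on $M'$ we have $\<\nabla f, \nabla u\> = \<\Lambda, \Hess u\>$, and
$\<\nabla \log v, \nabla u\>$ is the trace of $\Hess u$ over the vertical space.

2. On $M'$ we have $\Delta f = -\<\Lambda, \Ric\> + Q$, where
\[
Q = \sum_k \alpha_k \|\Omega_k\|^2 + 2 \sum_{i<k} (\alpha_k - \alpha_i) \|\Pi_{ik}\|^2
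+ \frac14 \sum_{i,j,k} (\alpha_k - \alpha_i - \alpha_j) (c_{ij}^k)^2 \ge 0.
\]
If $Q \equiv 0$, then the horizontal distribution is integrable and $\Lambda$ is a derivation of $\n$ at every point.
\end{lemma}

\begin{proof}
Fix $t$ and let the indices $k, l$ run over those with $\alpha_k, \alpha_l \ge t$. Put $h_{kl} = \<X_k, X_l\>$, so
that $\log v_t = \frac12 \log \det (h_{kl}) + \mathrm{const}$. By the Killing equation,
\[
\nabla h_{kl} = -\nabla_{X_k} X_l - \nabla_{X_l} X_k, \qquad
\tfrac12 \Delta h_{kk} = \|\nabla X_k\|^2 - \Ric(X_k, X_k).
\]

1. At $x$ we have $\<\nabla \log v_t, \nabla u\> = -\sum_k \<\nabla_{X_k} X_k, \nabla u\> = \sum_k \Hess u (X_k, X_k)$.
It remains to integrate over $t$.

2. By the parallelogram identity, at $x$,
\begin{align*}
\Delta \log v_t &= \frac12 \sum_k \Delta h_{kk} - \frac12 \sum_{k,l} \|\nabla h_{kl}\|^2 \\
&= \sum_k \bigl( \|\nabla X_k\|^2 - \Ric(X_k, X_k) \bigr) - 2 \sum_{k,l} \|\nabla_{X_l} X_k\|^2
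+ \frac12 \sum_{k,l} \|[X_k, X_l]\|^2.
\end{align*}
Split the skew-symmetric operator $\nabla X_k$ into blocks according to $T_xM = \n_t \oplus \n_t^\perp$. The
off-diagonal blocks cancel in this expression. For Killing fields,
\[
2\<\nabla_X Y, Z\> = \<[X,Y],Z\> + \<[Y,Z],X\> + \<[X,Z],Y\>,
\]
and if $X, Y, Z$ belong to our basis, at most one of the three terms is nonzero at $x$. So the squared norms of the
$\n_t$-blocks sum up to $\frac34 \sum_{k,l} \|[X_k,X_l]\|^2$. Computing the $\n_t^\perp$-blocks by the same formula we
obtain
\begin{multline*}
\Delta \log v_t = \sum_k \Bigl( -\Ric(X_k,X_k) + \|\Omega_k\|^2 + 2 \sum_{\alpha_i < t} \|\Pi_{ik}\|^2
+ \frac14 \sum_{\alpha_i, \alpha_j < t} (c_{ij}^k)^2 \Bigr) \\
- \frac14 \sum_{k,l} \|[X_k, X_l]\|^2.
\end{multline*}
After the integration over $t$, a nonzero $(c_{ij}^k)^2$ acquires the coefficient
$\frac14 (\alpha_k - \max(\alpha_i, \alpha_j)) - \frac14 \min(\alpha_i, \alpha_j)$, and the formula follows. For the
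last claim, note that $\<[Y,Z], X_k\> = -2\Omega_k(Y,Z)$ for horizontal fields $Y, Z$.
\end{proof}

Now let $\n \subset \g$ be $\Ad G$-invariant. It is a nilpotent ideal, so $\ad_X$ is nilpotent on $\g$ for $X \in \n$.
Hence $\n$ annihilates every smooth density. By \eqref{eq:det},
\begin{equation}\label{eq:equiv}
f \circ \gamma - f = \log v \circ \gamma - \log v = -\log |\det \Ad_{\gamma|\n}|, \qquad \gamma \in G.
\end{equation}
Let $\mathbb{T}$ be the maximal torus of the center of $G_0$. If $X \in \n$ generates a relatively compact subgroup,
then $\ad_X$ is both semisimple and nilpotent, so $X$ lies in the Lie algebra of $\mathbb{T}$. This applies to any
$X \in \n$ having a zero. As an effective action of a torus has a free orbit, $M' \ne \varnothing$. Therefore, if
$\Ric \le -g$, the function $f$ is subharmonic and $M'$ has full measure. Lemma~\ref{l:f} and assertion 1 of
Lemma~\ref{l:parts} now give the following.

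\begin{lemma}\label{l:basic}
Let $-\kappa g \le \Ric \le -g$. For any smooth positive density of integral $1$ such that
$\|\xi\|, \|\Hess \rho\| \in L^2(\nu)$,
\[
b + \int Q \, d\nu \le \int \xi f \, d\nu = \int \<\Lambda, \Hess \rho\> \, d\nu.
\]
\end{lemma}

\begin{proof}[Proof of assertion 1 of Theorem~\ref{th:spec}]
Let $V = \sum_{k \ge k_0} (1 - \zeta_{2^k})$, with $k_0$ large. This is a smooth $G$-invariant nonnegative function
with a bounded gradient, and $V \to \infty$ as $d \to \infty$. For $\varepsilon > 0$, let $\la_\varepsilon$ be the
infimum of $\int_{M/G} (\|\nabla \psi\|^2 + \varepsilon V \psi^2)$ over the half-densities with
$\int_{M/G} \psi^2 = 1$. Using test functions of the form $\zeta_R \psi$ we see that
$\la_\varepsilon \to \la(M,G)$ as $\varepsilon \to 0$.

By the Rellich theorem and the growth of $V$, the infimum $\la_\varepsilon$ is attained by some $\psi \ge 0$. Varying
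$\psi$ in the directions $\int_G \delta(\gamma)^{1/2} \, u \circ \gamma^{-1} \, d\gamma$, $u \in C_c^\infty(M)$, we
find that $\Delta \psi = (\varepsilon V - \la_\varepsilon) \psi$ weakly on $M$. So $\psi$ is smooth and positive. For
$w = \psi^2$ we get
\begin{equation}\label{eq:ground}
\Delta \rho = \tfrac12 q + 2 \la_\varepsilon - 2 \varepsilon V, \qquad \int q \, d\nu \le 4 \la_\varepsilon.
\end{equation}
For $Z = \frac12 \nabla q = \nabla_\xi \xi$, the Bochner formula gives
\[
\Div Z - \<Z, \xi\> = \|\Hess \rho\|^2 + \Ric(\xi, \xi) - 2 \varepsilon \, \xi V.
\]
Applying \eqref{eq:div} to $\zeta_R^2 Z$ we obtain
\[
\int \zeta_R^2 \|\Hess \rho\|^2 d\nu \le 4 \kappa \la_\varepsilon + C \varepsilon \la_\varepsilon^{1/2}
+ \frac{C \la_\varepsilon^{1/2}}{R} \Bigl( \int \zeta_R^2 \|\Hess \rho\|^2 d\nu \Bigr)^{1/2},
\]
and therefore
\begin{equation}\label{eq:hessbound}
\int \|\Hess \rho\|^2 d\nu \le 4 \kappa \la_\varepsilon + C \varepsilon \la_\varepsilon^{1/2},
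\end{equation}
with $C$ independent of $\varepsilon$. As $\|\Lambda\|^2 = b$, the left-hand side is at least $b$, by
Lemma~\ref{l:basic} and the Cauchy--Schwarz inequality. Letting $\varepsilon \to 0$ we get $b \le 4 \kappa \la(M,G)$.

For the second claim, let $G$ be the normalizer of $\n$ in $\Isom(M)$. It is closed and contains $\Gamma$. Given
$u \in C_c^\infty(M/\Gamma)$, define a locally Lipschitz half-density $\psi \ge 0$ by
$\psi(x)^2 = \int_{\Gamma \backslash G} u(\gamma x)^2 d\gamma$. Then
$\|\nabla \psi\|^2(x) \le \int_{\Gamma \backslash G} \|\nabla u\|^2(\gamma x) d\gamma$. Unfolding the integrals gives
$\int_{M/G} \psi^2 = \int_{M/\Gamma} u^2$ and $\int_{M/G} \|\nabla \psi\|^2 \le \int_{M/\Gamma} \|\nabla u\|^2$. Hence
$\la_0(M/\Gamma) \ge \la(M,G)$.
\end{proof}

\section{The case of equality. Proof of Theorem~\ref{th:standard}}
\label{s:standard}

From now on $\Ric = -g$. In this section $\n$ is the nilradical of $\g$, $N \subset G_0$ is the corresponding closed
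connected subgroup, $n = \dim \n$ and $b = b(\n)$. If $\n = 0$, we set $f$, $Q$ and $\Lambda$ equal to zero.

\begin{proposition}\label{p:hess}
Let $w$ be a positive harmonic density of integral $1$. Then $N$ is simply connected and acts freely, and
\[
\Hess \rho = \Lambda, \qquad Q = 0, \qquad \Delta \rho = q = b.
\]
\end{proposition}

\begin{proof}
We have $\Delta \rho = q$, and $q$ is bounded by (A). For $Z = \frac12 (\nabla q - q \xi)$, the Bochner formula gives
$\Div Z - \<Z, \xi\> = \|\Hess \rho\|^2 - q$. As $\|Z\| \le C(1 + \|\Hess \rho\|)$, applying \eqref{eq:div} to
$\zeta_R^2 Z$ and letting $R \to \infty$ we obtain
\begin{equation}\label{eq:JI}
\int \|\Hess \rho\|^2 d\nu = \int q \, d\nu < \infty.
\end{equation}

First apply Lemma~\ref{l:basic} to the Lie algebra of $\mathbb{T}$ in place of $\n$. Automorphisms of a torus have
determinant $\pm 1$, so the corresponding function $f$ is $G$-invariant by \eqref{eq:equiv}. Assertion 2 of
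Lemma~\ref{l:parts} then gives $\dim \mathbb{T} \le 0$. The maximal compact subgroup of the connected nilpotent group
$N$ is a torus, and we saw that it lies in $\mathbb{T}$. So it is trivial. It follows that $N$ is simply connected and
acts freely. In particular, $M' = M$.

Let $\rg$ be the radical of $\g$. An automorphism of $\g$ has determinant $\pm 1$ on the semisimple algebra $\g/\rg$.
It has finite order on $\rg/\n$, because it permutes the finitely many complex weights of the adjoint representation
of $\rg$, whose common kernel is $\n$. So $\delta(\gamma) = |\det \Ad_{\gamma|\n}|$, and $f - \rho$ is $G$-invariant
by \eqref{eq:equiv}. By assertion 2 of Lemma~\ref{l:parts}, $\int \xi f \, d\nu = \int q \, d\nu$. Together with
\eqref{eq:JI} and Lemma~\ref{l:basic}, this gives
\[
\int \|\Hess \rho - \Lambda\|^2 d\nu = \int (q - 2 \, \xi f + b) \, d\nu = b - \int \xi f \, d\nu \le - \int Q \, d\nu.
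\]
So $Q = 0$ and $\Hess \rho = \Lambda$. Taking the trace we get $\Delta \rho = b$.
\end{proof}

\begin{proof}[Proof of assertion 2 of Theorem~\ref{th:spec}]
If $G$ is cofinite, then by Proposition~\ref{p:hess} the half-density $\psi = w^{1/2}$ satisfies
$\int_{M/G} \|\nabla \psi\|^2 = b/4$. By assertion 1, it is a minimizer.

Conversely, suppose that the infimum equals $b/4$ and is attained. Then \eqref{eq:ground} and \eqref{eq:hessbound}
hold with $\varepsilon = 0$, so $\Delta \rho = \frac12 (q + b)$ and $\int \|\Hess \rho\|^2 d\nu \le b$. By
Lemma~\ref{l:basic}, $\int \|\Hess \rho - \Lambda\|^2 d\nu \le b - 2b + b = 0$. Hence $\Delta \rho = b$ and $q = b$, so
$w$ is harmonic.
\end{proof}

For the rest of the section, $G$ is cofinite, $\n \ne 0$, and $w$ is as in Proposition~\ref{p:hess}. By
Lemma~\ref{l:f}, the horizontal distribution of the Riemannian submersion $M \to M/N$ is integrable. So its leaves are
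complete and totally geodesic. The field $\xi$ is tangent to the leaves and is parallel along them, since
$\Hess \rho = \Lambda$. Its time-one flow $\sigma$ commutes with $G$ and acts isometrically on every leaf. For
$U \in \n$ we have $\frac12 \xi \|U\|^2 = \Hess \rho (U,U) = \<\Lambda U, U\>$, and so
\begin{equation}\label{eq:expand}
\|U\| \circ \sigma \ge e^{\alpha_1} \|U\|.
\end{equation}

\begin{lemma}\label{l:recur}
1. Every horizontal leaf meets every $N$-orbit exactly once.

2. There is no nonzero $\Ad G$-invariant linear form on $\n$.
\end{lemma}

\begin{proof}
As $\Div (w \xi) = 0$ and the integral over $M/G$ does not depend on $\chi$, the map $\sigma$ preserves $\nu$. So if a
measurable $G$-invariant function $F : M \to [0, \infty)$ satisfies $F \circ \sigma \ge e^{\alpha_1} F$, then $F = 0$
almost everywhere, because $F \circ \sigma$ and $F$ have the same distribution.

1. For $R \in \mathbb{N}$, let $F(x)$ be the supremum of $\|U(x)\|$ over those $U \in \n$ for which $x$ can be joined
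to $\exp(U) x$ by a horizontal curve of length less than $R$. The function $F$ is finite, as the action is proper and
$\exp : \n \to N$ is a diffeomorphism. It is lower semicontinuous and $G$-invariant, and
$F \circ \sigma \ge e^{\alpha_1} F$ by \eqref{eq:expand}. So $F = 0$ for every $R$. This means that the flat principal
bundle $M \to M/N$ has trivial holonomy.

2. If $\omega$ were such a form, the function $F(x) = \min \{\|U(x)\| \,|\, \omega(U) = 1\}$ would be positive and
$G$-invariant and would satisfy $F \circ \sigma \ge e^{\alpha_1} F$.
\end{proof}

Fix a leaf $P$. Then $M = N \times P$, and $g$ is determined by the metric of $P$ and by the inner products $h_y$
induced on $\n$ at the points $y \in P$. For $Z \in TP$, define an $h$-symmetric operator $L_Z$ on $\n$ by
$Zh = 2h(L_Z \cdot, \cdot)$. The connection $D_Z = \partial_Z + L_Z$ on $P \times \n$ preserves $h$. We couple it with
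the Levi-Civita connection of $P$. The Maurer--Cartan equation for $2L = h^{-1} dh$ gives
\begin{equation}\label{eq:codazzi}
(D_Y L)_Z = (D_Z L)_Y, \qquad R^D(Y,Z) = -[L_Y, L_Z].
\end{equation}
For an orthonormal frame $\{Z_i\}$ on $P$, write $L_i = L_{Z_i}$ and $D_i = D_{Z_i}$, and put
\[
\tau = \sum\nolimits_i (D_i L)_{Z_i}, \qquad T(Y,Z) = \Tr (L_Y L_Z), \qquad \eta = \nabla \log v.
\]
The equation $\tau = 0$ says that $h$ is a harmonic map to the symmetric space of inner products on $\n$. We have
$\<\eta, Z\> = \Tr L_Z$ and $L_\xi = \Lambda$, and $\Delta u = \Delta_P u + \eta u$ for $N$-invariant functions $u$. By
O'Neill's formulas (\cite[9.36]{Be}, \cite[Theorem~2.2]{BL1}), the vertical and the horizontal parts of the Einstein
equation are
\begin{equation}\label{eq:einstein}
\tau + L_\eta = \ric + \id, \qquad \Ric_P = T - \id + \Hess_P \log v,
\end{equation}
where $\ric$ is the Ricci operator of $(\n, h)$.

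\begin{proposition}\label{p:soliton}
All the $L_Z$'s are derivations of $\n$, and
\[
\ric = \Lambda - \id, \qquad \eta = \xi, \qquad \tau = 0, \qquad \Ric_P = T - \id.
\]
\end{proposition}

\begin{proof}
Let $s = -\Tr \ric = \frac14 \|\mu\|^2$ and $a = n - b = \|\Lambda - \id_\n\|^2$. As $D_Z \mu = L_Z . \mu$, we have
$Zs = \frac12 \<L_Z . \mu, \mu\>$ and $\Delta_P s = \frac12 \<\tau . \mu, \mu\> + \sum_i \|L_i . \mu\|^2$. By
\eqref{eq:ricnil} and \eqref{eq:einstein},
\begin{equation}\label{eq:scal}
\Delta s = 2 (\|\ric\|^2 - s) + \sum\nolimits_i \|L_i . \mu\|^2.
\end{equation}
Since $\Lambda$ is a derivation, $s = \<\ric, \Lambda - \id\>$, so $s^2 \le a \|\ric\|^2$. If $a = 0$, then $s = 0$.
Otherwise $\Delta s \ge 2s(s/a - 1)$ and (B) applies. In both cases $s \le a$.

The trace of the first equation of \eqref{eq:einstein} is $\Delta \log v = n - s \ge b$, while
$\xi \log v = \Tr \Lambda = b$. Assertion 1 of Lemma~\ref{l:parts} with $F = \log v$ now shows that $s \equiv a$. Then
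$\|\ric\|^2 - s = \|\ric - \Lambda + \id\|^2$, and \eqref{eq:scal} implies that $\ric = \Lambda - \id$ and
$L_Z \in \Der(\n)$.

It follows that $T(\xi, Z) = \Tr (\Lambda L_Z) = \Tr L_Z = \<\eta, Z\>$. As $\xi$ is parallel on $P$ and $\xi \log v$
is constant, the second equation of \eqref{eq:einstein} gives $T \xi = \xi$. So $\eta = \xi$. Then $L_\eta = \Lambda$
and $\Hess_P \log v = 0$, and the remaining claims follow from \eqref{eq:einstein}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:standard}]
For $\n = 0$ there is nothing to prove. Otherwise, combine Proposition~\ref{p:hess}, assertion 1 of
Lemma~\ref{l:recur} and Proposition~\ref{p:soliton}. The positive symmetric derivation $\Lambda = \ric + \id$ is
pre-Einstein by \eqref{eq:ricnil}.
\end{proof}

\section{Orbits of the isometry group. Proof of Theorem~\ref{th:structure}}
\label{s:structure}

\subsection{The geometry of the section}

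We keep the assumptions and the notation of Proposition~\ref{p:soliton}.

\begin{lemma}\label{l:T}
1. $T \le \id$.

2. If $TY = Y$ for some $Y \in T_yP$, then $(D_Z L)_Y = 0$ and $[L_Z, L_Y] = 0$ for all $Z \in T_yP$.

3. Let $Y$ be a parallel field on $P$. Then $TY = Y$, the derivation $L_Y$ of $\n$ is constant on $P$ and commutes
with all the $L_Z$'s, and $Y$ is a gradient.
\end{lemma}

\begin{proof}
By \eqref{eq:codazzi} and the equation $\tau = 0$, commuting the derivatives gives
$\sum_i (D^2_{i,i} L)_Z = L_{\Ric_P Z} - \sum_i [[L_i, L_Z], L_i]$. As $\Ric_P = T - \id$, the rough Laplacian of $T$
satisfies
\begin{equation}\label{eq:DeltaT}
\tfrac12 (\Delta_P T)(Z,Z) = \<(T^2 - T) Z, Z\> + \sum\nolimits_i \bigl( \|(D_i L)_Z\|^2 + \|[L_i, L_Z]\|^2 \bigr).
\end{equation}

1. Let $p = \dim P$ and $u = \Tr T^k$, $k \in \mathbb{N}$. As $T \ge 0$, the terms of $\Delta_P u$ which are quadratic
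in $\nabla T$ are nonnegative. By \eqref{eq:DeltaT} and H\"older's inequality,
\[
\Delta_P u \ge k \Tr (T^{k-1} \Delta_P T) \ge 2k (\Tr T^{k+1} - u) \ge 2k \, u \, ((u/p)^{1/k} - 1).
\]
Since $P$ is complete and $\Ric_P \ge -\id$, we get $\Tr T^k \le p$ from (B). This holds for all $k$, so $T \le \id$.

2. Extend $Y$ by the parallel translation along the geodesics issuing from $y$. The function $T(Y,Y)$ has a maximum
at $y$, so $(\Delta_P T)(Y,Y) \le 0$ there. The claim follows from \eqref{eq:DeltaT}.

3. We have $\Ric_P Y = 0$, so $TY = Y$. By assertion 2, $D_Z(L_Y) = 0$ and $[L_Z, L_Y] = 0$, hence
$\partial_Z (L_Y) = 0$. For an eigenvalue $c$ of $L_Y$, let $v^{(c)}$ be the $h$-volume of a fixed basis for the
corresponding eigenspace. The eigenspaces are $L_Z$-invariant, so
$Z \sum_c c \log v^{(c)} = \Tr (L_Y L_Z) = \<Y, Z\>$.
\end{proof}

The group $G$ permutes the horizontal leaves. If $X \in \g$ is horizontal at some point of $P$, then its trajectory
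through that point is horizontal, so its flow preserves $P$. Therefore $\g = \cg \oplus \n$, where $\cg$ consists of
the fields tangent to $P$.

\begin{lemma}\label{l:parallel}
Suppose that $G$ acts trivially on $\g/\n$. Then for any $X \in \cg$, the field $Y = X_{|P}$ is parallel on $P$, and
$A = \ad_{X|\n}$ is an $h$-normal operator with the symmetric part $L_Y$.
\end{lemma}

\begin{proof}
The symmetric part of $A$ is $L_Y$, since $X \|U\|^2 = 2 \<[X,U], U\>$ for $U \in \n$. We can assume that
$Y \not\equiv 0$. Let $F$ be the logarithm of the length of the horizontal part of $X$. By the assumption, $F$ is
$G$-invariant, and $F_{|P} = \log \|Y\|$. As $\xi$ is $G$-invariant and parallel on $P$, we have
$\nabla_\xi Y = [\xi, Y] = 0$, so $\eta F = \xi F = 0$. Apply Lemma~\ref{l:f} on $P$ to the algebra $\R Y$. Where
$Y \ne 0$, we get
\[
\Delta F = \Delta_P F \ge 1 - T(Y,Y)/\|Y\|^2 \ge 0, \qquad \<\nabla F, \nabla u\> = \Hess u (Y,Y)/\|Y\|^2,
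\]
for any $G$-invariant $u$. By assertion 1 of Lemma~\ref{l:parts}, $\int \Delta F \, d\nu \le 0$. So
$T(Y,Y) = \|Y\|^2$, and hence $TY = Y$ on $P$.

The operator $A$ is constant, so $D_Z A = [L_Z, A]$, and $D_Z (L_Y)$ is the symmetric part of $[L_Z, A]$. By assertion
2 of Lemma~\ref{l:T},
\[
Z \|Y\|^2 = Z \Tr L_Y^2 = 2 \Tr (L_Y [L_Z, A]) = 2 \Tr ([L_Y, L_Z] A) = 0.
\]
So the Killing field $Y$ has constant length, and $\|\nabla Y\|^2 = \Ric_P(Y,Y) = 0$ on $P$. Finally, $[L_Y, A]$ is
symmetric, so $[L_Y, A] = D_Y (L_Y) = 0$. Thus $A$ is normal.
\end{proof}

\subsection{Passage to the full isometry group}
\label{ss:full}

Let $I = \Isom(M)$. It is cofinite by Lemma~\ref{l:cofinite}. Now let $\g$ denote the Lie algebra of $I$, and $\rg$
its radical. If $\g = 0$, Theorem~\ref{th:structure} holds with $B = M$, so we assume that $\g \ne 0$.

Take an Iwasawa decomposition $\g/\rg = \kg \oplus \ag \oplus \n_+$, with the compact ideals included in $\kg$, and a
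maximal abelian subalgebra $\tg$ of the centralizer of $\ag$ in $\kg$. Let $\s \subset \g$ be the preimage of
$\tg \oplus \ag \oplus \n_+$. It is a nonzero solvable subalgebra. As $\tg \oplus \ag$ is a Cartan subalgebra of
$\g/\rg$, there exists $X_0 \in \s$ such that $\ad_{X_0}$ is invertible on $\g/\s$. In particular, $\s$ is its own
normalizer. The subalgebras $\tg \oplus \ag \oplus \n_+$ arising from all the possible choices form a single orbit of
a maximal compact subgroup of the adjoint group of $\g/\rg$. Hence the normalizer of $\s$ in $I$ is cocompact in $I$.

This normalizer permutes the finitely many complex weights of the representation of $\s$ on $\g$. Let $H$ be its
subgroup of finite index which fixes all of them. Then $H$ is closed, has the Lie algebra $\s$, and is cofinite by
Lemma~\ref{l:cofinite}. We apply the preceding results to $H$. So $\n$ is now the nilradical of $\s$,
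$M = N \times P$, and $\s = \cg \oplus \n$.

By assertion 2 of Lemma~\ref{l:recur}, all the weights vanish on $\n$. Their common kernel consists of
$\ad$-nilpotent elements, so it equals $\n$. This has two consequences. First, $H$ acts trivially on $\s/\n$, so
Lemma~\ref{l:parallel} applies. Second, adding an element of $\n$ to $X_0$ does not change the eigenvalues of
$\ad_{X_0}$ on $\g/\s$, so we can take $X_0 \in \cg$.

\begin{proof}[Proof of Theorem~\ref{th:structure}]
Let $E$ be the Euclidean space of all the parallel fields on $P$. It contains $\xi$. By assertion 3 of
Lemma~\ref{l:T}, its elements are gradients, so $P$ is a Riemannian product $E \times B$. Moreover, the $L_Y$'s,
$Y \in E$, are constant commuting symmetric derivations with $\Tr L_Y^2 = \|Y\|^2$, and
\[
h_{(Y,z)} = h_{z}(e^{L_Y} \cdot, e^{L_Y} \cdot), \qquad \text{where } h_z = h_{(0,z)}.
\]
Let $Y \in E$ act on $M = N \times E \times B$ by the automorphism $e^{-L_Y}$ of $N$ and by the translation of $E$.
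This action is isometric. Together with $N$, it generates a simply connected solvable group
$S = E \ltimes N \subset I_0$, which is simply transitive on every $N \times E \times \{z\}$. So $M = S \times B$ and
$g = g_z + g_B$, with the $g_z$'s left-invariant.

1. The metric Lie algebra of $(S, g_z)$ is the orthogonal extension of the nilsoliton $(\n, h_z)$, with
$\ric = -\id + L_\xi$, by an abelian algebra of symmetric derivations which contains $L_\xi$ and carries the inner
product $\Tr L_Y^2$. Such an extension is standard and Einstein, with the constant $-1$ \cite[Proposition~4.3]{L2}.
Along a curve $z(t)$ in $B$, solve the equation $\dot A = A L_{\dot z}$, $A(0) = \id$. Then $A(t)$ is an automorphism
of $\n$ commuting with all the $L_Y$'s, $Y \in E$, and $h_{z(t)} = h_{z(0)}(A(t) \cdot, A(t) \cdot)$. So the metrics
$g_z$ are pairwise isometric.

2. For $Z \in TB$, the trace of the shape operator of $S \times \{z\}$ in the direction $Z$ is, up to sign,
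$\Tr L_Z = \<\xi, Z\> = 0$. So the $S$-orbits are minimal.

For $W \in \g$, let $W^\top$ be the component of $W_{|P}$ tangent to $P$. It is a Killing field on $P$, as $P$ is
totally geodesic. We claim that $W^\top \in E$. For $W \in \s$ this follows from Lemma~\ref{l:parallel}. In
particular, $Y = X_{0|P}$ is parallel. The flow of $X_0$ preserves $P$, so $[X_0, W]^\top = [Y, W^\top]$ for any
$W \in \g$. Therefore
\[
(\ad_{X_0}^2 W)^\top = \nabla_Y \nabla_Y W^\top = R_P(Y, W^\top) Y = 0.
\]
As $\ad_{X_0}$ is invertible on $\g/\s$, we have $\g = \s + \ad_{X_0}^2 \g$, and the claim follows. We have also shown
that
\begin{equation}\label{eq:tangent}
\g(y) = \s(y) \quad \text{for all } y \in P.
\end{equation}
So every $S$-orbit is open and closed in the $I_0$-orbit containing it, and the two coincide.

3. By assertion 2 of Lemma~\ref{l:T}, the directions from $E$ contribute nothing to $\tau$. So $h_{|B}$ is harmonic.
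The formula for $\Ric_B$ is the restriction to $B$ of $\Ric_P = T - \id \le 0$.
\end{proof}

\section{Applications of Theorem~\ref{th:structure}}
\label{s:appl}

\begin{proof}[Proof of Theorem~\ref{th:split}]
(a) By Lemma~\ref{l:cofinite}, the group $G_0$ is cofinite, and hence so is $I_0$. We have $M/I_0 = B$. As the orbits
are minimal, $\Delta$ acts on the $I_0$-invariant functions as $\Delta_B$. So the stationary measure on $B$
annihilates $\Delta_B C_c^\infty(B)$, and is therefore given by a positive integrable harmonic function. In other
words, the trivial group is cofinite on $B$. As $\Ric_B \ge -g_B$, the volume of $B$ is finite by assertion 3 of
Lemma~\ref{l:cofinite}.

The space of inner products on $\n$ is a Hadamard manifold. If $r$ is the distance to a point in it, then
$F = (1 + r^2)^{1/2}$ has a bounded gradient and a positive definite Hessian. The harmonic map $h$ has a bounded
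differential, since $\Ric_B \le 0$. So $F \circ h$ has a bounded gradient, and
$\Delta_B (F \circ h) = \sum_i \Hess F (dh Z_i, dh Z_i) \ge 0$. Integrating against the functions \eqref{eq:zeta} on
$B$ we find that $\int_B \Delta_B (F \circ h) = 0$. Hence $h$ is constant, and $g_z$ does not depend on $z$.

(b) By Lemma~\ref{l:cofinite}, $\int_{M/G} 1 < \infty$. We use the notation of Section~\ref{ss:full} and can assume
that $\g \ne 0$. Let $\n_0$ be the nilradical of $\g$. Proposition~\ref{p:hess} applied to $I$ gives a bounded
$I$-invariant field $\xi_0$ with $\Div \xi_0 = b(\n_0)$. By \eqref{eq:div} for the group $G$ and a constant density,
\[
b(\n_0) \int_{M/G} \zeta_R = - \int_{M/G} \<\xi_0, \nabla \zeta_R\> \to 0 \quad \text{as } R \to \infty.
\]
So $\n_0 = 0$, that is, $\g$ is semisimple. Then $\s = \tg \oplus \ag \oplus \n_+$, and $\n$, the common kernel of the
weights, is $\n_+$.

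If $X \in \cg \cap (\tg \oplus \n)$, the operator $\ad_{X|\n}$ has imaginary eigenvalues. It is normal by
Lemma~\ref{l:parallel}, so it is skew-symmetric. Hence $\|Y\|^2 = \Tr L_Y^2 = 0$ for $Y = X_{|P}$. By
\eqref{eq:tangent}, the $I_0$-orbits have dimension at most $\dim \ag + \dim \n_+$. An isotropy group is compact, so
its Lie algebra lies in a conjugate of $\kg$. By the dimension count, it coincides with that conjugate. Thus the
orbits are symmetric spaces of noncompact type.

The group $I_0$ acts trivially on $B$ and permutes the submanifolds $\{x\} \times B$, which are orthogonal to its
orbits. So it acts on $S \times B$ through the first factor, and all the $g_z$'s are invariant metrics on the same
symmetric space. Such metrics have the same Levi-Civita connection, hence the same Ricci tensor. So
$g_z = -\Ric(g_z)$ does not depend on $z$. Finally, $\Isom(B)_0 \subset I_0$ acts trivially on $B$, so $\Isom(B)$ is
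discrete.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:volume}]
Let $M$ be the universal cover, scaled so that $\Ric = -g$, and let $\Gamma$ be the group of deck transformations. It
is unimodular and cofinite. By Theorem~\ref{th:split}, $M = S \times B$, where $S$ is symmetric and $\Isom(B)$ is
discrete. The manifold $B$ is simply connected and, being Einstein, analytic. So its local Killing fields extend to
global ones \cite{No}, and hence vanish.

It remains to split a subgroup of finite index of $\Gamma$, which is done by a well-known argument (compare
\cite{E, F, FW}). The isometries of $M$ permute the $I_0$-orbits, so $I = \Isom(S) \times \Isom(B)$ and
$I_0 = \Isom(S)_0$. Passing to a subgroup of finite index we can assume that $\Gamma \subset I_0 \times \Isom(B)$. Let
$\Gamma_1 = \Gamma \cap I_0$ and $\Gamma_2 = \Gamma \cap \Isom(B)$. Take a ball $\mathcal{U} \subset B$ disjoint from
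its images under all the nontrivial isometries of $B$. Then $(S/\Gamma_1) \times \mathcal{U}$ embeds in $M/\Gamma$, so
$\Gamma_1$ is a lattice in $I_0$. By the Borel density theorem, the normalizer of $\Gamma_1$ in $I_0$ is discrete, so
$\Gamma_1$ has finite index in it. This normalizer contains the projection of $\Gamma$ to $I_0$. Therefore
$\Gamma_1 \times \Gamma_2$ has finite index in $\Gamma$, and $(S/\Gamma_1) \times (B/\Gamma_2)$ is the required cover.
\end{proof}

The following example shows that Theorem~\ref{th:split} does not extend to all cocompact groups. Metrics of this kind
are constructed in much greater generality in \cite{LT}; we include the verification in the simplest case.

\begin{example}\label{ex:higgs}
Let $\Sigma \to \Sigma'$ be a nonconstant holomorphic map between closed hyperbolic surfaces having a point of local
degree at least $3$. Identify the universal cover of $\Sigma'$ with the space $\mathrm{SL}(2,\R)/\mathrm{SO}(2)$ of
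inner products of determinant $1$ on $\n = \R^2$. The map lifts to an equivariant harmonic map $h$ from the universal
cover $B$ of $\Sigma$ to that space. As $h$ is conformal, $\frac14 \Tr ((h^{-1} dh)^2) = \vartheta g_0$, where $g_0$
is the hyperbolic metric and $\vartheta \ge 0$ is a smooth function on $\Sigma$. The equation
$\Delta_{g_0} u = e^{2u} - 1 - \vartheta$ on $\Sigma$ has a solution, since $0$ is a subsolution and a large constant
is a supersolution. The metric $g_B = e^{2u} g_0$ satisfies $\Ric_B = -g_B + \vartheta g_0$. Consider
\[
M = \R^2 \times \R \times B, \qquad g = e^{\sqrt2 \, t} h_z + dt^2 + g_B.
\]
Here $L_{\partial_t} = \id/\sqrt2$ and $\eta = \sqrt2 \, \partial_t$, so both equations \eqref{eq:einstein} hold. The
mixed components of the Ricci tensor vanish, because $-\id_{\R^2}$ is an isometry. So $\Ric = -g$. The group
$\R \ltimes \R^2$ and the deck transformations of $B$, combined with the corresponding elements of
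$\mathrm{SL}(2,\R)$, generate a cocompact group of isometries.

Suppose that the $I_0$-orbits are totally geodesic. They contain the submanifolds $\R^2 \times \R \times \{z\}$, whose
second fundamental forms span $T_zB$ when $dh_z \ne 0$. So $M$ is homogeneous. Over a point of local degree at least
$3$, the curvature tensor is that of the product of a $3$-space of curvature $-\frac12$ and a surface of curvature
$-1$, and by homogeneity the same is true everywhere. The Jacobi operator of $\partial_t$ has rank two, with the image
$\R^2$. For such a curvature tensor, this forces $\partial_t$ and $\R^2$ to span the three-dimensional factor. But by
the Gauss equation, the sectional curvature of the plane $\R^2$ is $-\frac12 + \frac12 \sum_{i=1}^2 \Tr L_{Z_i}^2$,
where $Z_1, Z_2$ is an orthonormal basis for $T_zB$. This exceeds $-\frac12$ when $dh_z \ne 0$, a contradiction.
Hence the decomposition of Theorem~\ref{th:structure} is not a Riemannian product.
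\end{example}

\end{document}
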